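\documentclass[reqno,11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,mathtools,fullpage,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\BPS}{\mathrm{BPS}}
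\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{On the log-local factor and BPS integrality for affine log Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The log-local principle, combined with Gopakumar--Vafa integrality, forces strong congruences on counts of maximally tangent rational curves. We prove that these congruences do not need a local geometry. They hold, at all but finitely many primes, for every affine log Calabi--Yau pair with maximal boundary, in any dimension, for arbitrary contact orders and one descendent point insertion. No boundary component is assumed to be nef, and for surfaces no prime is excluded. The proof is by reduction modulo $p$, where the $p$-part of the log-local factor is the order of an infinitesimal group of reparametrisations. As a consequence, constant terms of products of theta functions satisfy supercongruences modulo $p^{2r}$.
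\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$ and let $D=D_1+\cdots+D_l$ be an anticanonical divisor with simple normal crossings. Suppose for the moment that $l=2$ and that both components are nef. A curve class $\beta$ with $d_j=\beta\cdot D_j>0$ then determines two numbers:
\begin{itemize}
\item the number $N_\beta$ of rational curves through a general point which meet each $D_j$ in a single point, with tangency $d_j$;
\item the one-point Gromov--Witten invariant of the Calabi--Yau manifold $\Tot(\cO_X(-D_1)\oplus\cO_X(-D_2))$.
\end{itemize}
According to the \emph{log-local principle} of van Garrel, Graber and Ruddat \cite{vGGR}, the first should be $(-1)^{d_1+d_2}d_1d_2$ times the second. The second is expected to obey the multiple cover formula of \cite{KP}. Together, these predict that
\begin{equation}\label{eq:KP}
\frac{N_\beta}{(-1)^{d_1+d_2}\,d_1d_2}=\sum_{j\mid\beta}\frac{\BPS_{\beta/j}}{j^2}\qquad\text{with}\quad \BPS_\beta\in\ZZ .
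\end{equation}
Since $N_\beta$ is already an integer, \eqref{eq:KP} is a system of congruences between honest curve counts. For a line and a conic in $\PP^2$, where $N_d=\binom{2d}{d}$, they are congruences of Wolstenholme type.

Bousseau, Brini and van Garrel \cite{BBvG1} singled out two ways in which the principle should be extended: to the level of BPS invariants, and to pairs for which no local geometry is readily available. They proved it for nef toric pairs with descendent point insertions, and in \cite{BBvG2} they established it, along with \eqref{eq:KP}, for nef Looijenga pairs. Nefness is however a severe restriction. It fails for a cubic surface with a triangle of lines, and it is destroyed by the blow-ups that turn general contact orders into maximal tangency conditions.

In this paper we show that the BPS structure survives without it. Let $U=X\setminus D$ be affine, with $l$ arbitrary, and let $\sv=(v_1,\dots,v_k)$, $k\geq 2$, be any list of contact orders $v_i\in\ZZ_{\geq0}^l\setminus\{0\}$. Let $N(\sv,\beta)$ be the number of maps of class $\beta$ from a fixed general pointed $\PP^1$ which have these contact orders and pass through a general point of $U$. This is the enumerative form of the log invariant with insertion $\ev^*[\mathrm{pt}]\,\psi^{k-2}$, whose toric case is computed in \cite{BBvG1}. Write $d_i$ for the greatest common divisor of the entries of $v_i$, and define the \emph{log-local factor}
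\begin{equation}\label{eq:factor}
c(\sv):=\pm\gcd_{i<i'}\,(d_i\,d_{i'}),
\end{equation}
with the minus sign if and only if exactly one $d_i$ is odd. For $k=2$ this is $(-1)^{d_1+d_2}d_1d_2$. Define rational numbers $\BPS(\sv,\beta)$ by
\begin{equation}\label{eq:BPS}
\frac{N(\sv,\beta)}{c(\sv)}=\sum_{j\mid(\sv,\beta)}\frac{\BPS(\sv/j,\beta/j)}{j^2}.
\end{equation}
Our main result is the following; Section~\ref{sec:results} contains more precise and more general statements.

\begin{thm}\label{thm:intro}
Let $(X,D)$ be a log Calabi--Yau pair of any dimension, with maximal boundary and affine interior. There is an integer $M\geq1$, depending only on $(X,D)$, such that
\[
\BPS(\sv,\beta)\in\ZZ[1/M]
\]
for all contact orders $\sv$ and all curve classes $\beta$. If $X$ is a surface, one can take $M=1$.
\end{thm}

The proof explains where the factor \eqref{eq:factor} comes from. Let $m_1\leq m_2$ be the two smallest among the $p$-parts of the $d_i$, and put the least divisible contact point at $t=0$ and the interior point at $t=\infty$. In characteristic $p$, the counting problem is invariant under the group scheme
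\[
G=\{\,t\mapsto at+b \ :\ a^{m_2}=1,\ b^{m_1}=0\,\},
\]
whose order $m_1m_2$ is the $p$-part of $c(\sv)$. This group acts freely on separable solutions, while the inseparable solutions come from the problem $(\sv/p,\beta/p)$ by Frobenius. Two things then need to be proved. The first is that no curve degenerates under reduction modulo $p$, although generic smoothness is lost. The second is that the multiplicities of the inseparable solutions are correct modulo $m_1m_2$.

\subsection*{Relation to earlier work}

For two-component nef Looijenga pairs, \eqref{eq:KP} is proved in \cite{BBvG2} by solving the enumerative problem and comparing with quiver invariants. Schuler \cite{Sch} obtains BPS integrality in all genera for a class of two-component Looijenga pairs through the log-open correspondence. Curves with a single contact point on surfaces are the subject of \cite[Conjecture 6.2]{GPS} and \cite{Bou}. We know of no earlier integrality theorem covering general pairs of higher dimension. The counts $N(\sv,\beta)$ are those of Keel and Yu \cite{KY}, who control their degenerations in residue characteristic zero.

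The idea of proving integrality of instanton numbers one prime at a time is due to Kontsevich, Schwarz and Vologodsky \cite{KSV}; see also \cite{SVW,BV}, and \cite{Mul} for the link with Wolstenholme type congruences. Those works use Frobenius on the mirror or on generating functions, whereas we reduce the curves themselves. Our deformation to one computable local model follows the strategy of Ionel and Parker \cite{IP}. The use of an $\ell$-adic class as an obstruction to inseparable families of rational curves goes back to Shioda \cite{Shi}.

\begin{rmk}
We do not construct a local geometry, and we do not prove the log-local equality itself. We treat a single point insertion. In dimension at least three the method gives no information at primes of bad reduction.
\end{rmk}

\section{Setup}\label{sec:setup}

\subsection{Notation}

A \emph{pair} $(X,D)$ over an algebraically closed field consists of a smooth projective variety $X$ of dimension $n$ and a simple normal crossings divisor $D=D_1+\cdots+D_l$. We put $U=X\setminus D$ and $T=T_X(-\log D)$. The pair is \emph{affine} if $U$ is affine, and \emph{log Calabi--Yau} if $K_X+D\sim0$. It has \emph{maximal boundary} if $D$ has a zero-dimensional stratum. Curve classes are elements of $\Hom(\mathrm{NS}(X),\ZZ)$.

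\begin{defn}
A \emph{Calabi--Yau datum} $(\sv,\beta)$ consists of $k\geq2$ non-zero vectors $v_i=(v_{ij})_j\in\ZZ_{\geq0}^l$ and a curve class $\beta$ with $(K_X+D)\cdot\beta=0$.
\end{defn}

The last condition is automatic for log Calabi--Yau pairs. We set $d_i=\gcd_j v_{ij}$. Whenever a prime $p$ is fixed, $m_i$ denotes the largest power of $p$ dividing $d_i$, the $v_i$ are ordered so that $m_1\leq m_2\leq\cdots\leq m_k$, and
\begin{equation}\label{eq:eps}
\varepsilon:=\begin{cases}-1&\text{if } m_1=2<m_2,\\ \phantom{-}1&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Log invariants}\label{sec:log}

For distinct points $\sx=(x_1,\dots,x_k)$ of $\bA^1$ and $z\in U$, let $Y(\sv,\beta;\sx,z)$ be the scheme of maps $f\colon\PP^1\to X$ of class $\beta$ with
\begin{equation}\label{eq:Y}
f(\infty)=z,\qquad f^*D_j=\sum_{i=1}^k v_{ij}[x_i]\quad(1\leq j\leq l).
\end{equation}
It is of finite type, and the definition makes sense over any base. If $y_j$ is a local coordinate cutting out $D_j$, the second condition says that $f^*y_j$ is a unit times a fixed non-zero-divisor. Infinitesimal liftings of $f$ are obtained locally by lifting these units and the remaining coordinates. The tangent and obstruction spaces are therefore $H^0$ and $H^1$ of $f^*T(-\infty)$. They have equal dimension, because $\deg f^*T=0$.

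In characteristic zero and for general $z$, generic smoothness shows that $f^*T$ is generated by global sections at $\infty$. Having degree zero, it is trivial, so $Y(\sv,\beta;\sx,z)$ is finite and reduced. We define
\[
N(\sv,\beta):=\#\,Y(\sv,\beta;\sx,z)\qquad\text{for general }(\sx,z).
\]
If $(\sv,\beta)$ is not divisible by $j$, we agree that $Y(\sv/j,\beta/j;\sx,z)=\emptyset$ and $N(\sv/j,\beta/j)=0$.

\begin{rmk}\label{rmk:GW}
Let $(X,D)$ be affine log Calabi--Yau, with $D$ the support of a nef divisor. Suppose that $U$ contains a dense torus or satisfies the maximal degeneracy assumption of Gross and Siebert. Then these counts equal the genus zero log Gromov--Witten invariants with insertion $\ev^*[\mathrm{pt}]\,\psi^{k-2}$, by \cite[Theorem 1.1]{Joh}; see also \cite{Man}. We will not use this comparison.
\end{rmk}

\begin{rmk}\label{rmk:blowup}
Maps satisfying \eqref{eq:Y} lift uniquely to the blow-up of a stratum of $D$. The lift has the same $d_i$, and the resulting change of data commutes with scaling. We may thus blow up strata freely. Likewise, singular log smooth pairs, such as those of \cite{BBvG1}, are covered by passing to a toroidal resolution.
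\end{rmk}

\subsection{Good primes}

\begin{defn}\label{def:good}
Let $R$ be a complete discrete valuation ring with fraction field $K$ of characteristic zero and algebraically closed residue field $\kk$. A \emph{good model} is a smooth projective $R$-scheme $\cX$ with connected fibres, together with a relative simple normal crossings divisor $\cD=\sum_j\cD_j$, such that:
\begin{enumerate}[(i)]
\item $\cU=\cX\setminus\cD$ is affine;
\item $\mathrm{Pic}(\cX)\to\mathrm{NS}(\cX_{\overline K})$ is surjective;
\item for some prime $\ell$ invertible in $\kk$, there is a class $\omega\in H^n(\cU_\kk,\QQ_\ell)$ whose restriction to every dense open subset is non-zero.
\end{enumerate}
A prime $p$ is \emph{good} for a complex pair $(X,D)$ if there is a good model with $\operatorname{char}\kk=p$ whose generic fibre is isomorphic to $(X,D)$ over a common extension of $K$ and $\CC$.
\end{defn}

Condition (ii) can always be achieved by a finite extension of $R$. A curve in $\cX_\kk$ is said to have class $\beta$ if it has the same degree as $\beta$ on every line bundle of $\cX$. Since $\cD$ has relative normal crossings, the restriction maps
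\begin{equation}\label{eq:basechange}
H^n(\cU_\kk,\QQ_\ell)\longleftarrow H^n(\cU,\QQ_\ell)\longrightarrow H^n(\cU_{\overline K},\QQ_\ell)
\end{equation}
are isomorphisms \cite[Th.\ finitude, Appendice]{SGA}. We also write $\omega$ for its extension to $\cU$.

\begin{lem}\label{lem:good}
Condition (iii) is automatic if the generic fibre is log Calabi--Yau with maximal boundary. For an affine log Calabi--Yau pair with maximal boundary, all but finitely many primes are good.
\end{lem}

\begin{proof}
A zero-dimensional stratum gives a section of $\cX$ and an iterated residue $H^n(\cU,\QQ_\ell)\to\QQ_\ell$ compatible with \eqref{eq:basechange}. Over $\CC$ the residue is integration on a small torus, and the logarithmic volume form has a non-zero period on this torus. So some $\omega\in H^n(\cU_\kk,\QQ_\ell)$ has non-zero residue. The residue can be computed on any dense open subset, which gives (iii).

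For the second claim, spread the pair out over a subring $B\subset\CC$ which is smooth and of finite type over $\ZZ$, keeping the interior affine. If $p$ is not invertible in $B$, the localisation of $B$ at a minimal prime over $p$ is a discrete valuation ring, and a suitable extension of it serves as $R$.
\end{proof}

\begin{rmk}
In general (iii) is a non-supersingularity condition. If $D$ is smooth, it suffices that the residue of some $\omega$ be non-zero on every dense open subset of $\cD_\kk$. By the Gysin sequence, this always holds for an anticanonical curve in a del Pezzo surface. It holds for an anticanonical K3 surface in a Fano threefold if $\cD_\kk$ has Picard number less than $22$.
\end{rmk}

\section{Main results}\label{sec:results}

Our first theorem says that the invariants can be computed in the special fibre of a good model, in all degrees at once. We write $\len$ for the length of a finite scheme.

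\begin{thm}\label{thm:spec}
Let $(\cX,\cD)$ be a good model, with $\kk$ of any characteristic, and let $(\sv,\beta)$ be a Calabi--Yau datum on its geometric generic fibre. Let $x_1,\dots,x_k\in\kk$ be any distinct points and let $z$ be a geometric generic point of $\cU_\kk$. Then $Y(\sv,\beta;\sx,z)$ is finite, of length $N(\sv,\beta)$.
\end{thm}

The second theorem lives entirely in characteristic $p$, and needs no affineness.

\begin{thm}\label{thm:charp}
Let $(X,D)$ be a pair over an algebraically closed field of characteristic $p$ and let $(\sv,\beta)$ be a Calabi--Yau datum. Suppose that $x_1=0$ and that $Y(\sv,\beta;\sx,z)$ is finite. Then, with $\sx^p=(x_1^p,\dots,x_k^p)$,
\[
\len Y(\sv,\beta;\sx,z)\equiv\varepsilon\,\len Y(\sv/p,\beta/p;\sx^p,z)\pmod{m_1m_2}.
\]
\end{thm}

Combining the two, we obtain our integrality theorem.

\begin{thm}\label{thm:main}
Let $(X,D)$ be a complex affine pair and let $p$ be a good prime. For every Calabi--Yau datum,
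\begin{equation}\label{eq:main}
N(\sv,\beta)\equiv\varepsilon\,N(\sv/p,\beta/p)\pmod{m_1m_2},
\end{equation}
and $\BPS(\sv,\beta)$ is a $p$-adic integer.
\end{thm}

\begin{proof}
Theorem~\ref{thm:spec} identifies the two lengths in Theorem~\ref{thm:charp} with the two counts in \eqref{eq:main}. M\"obius inversion of \eqref{eq:BPS} gives
\[
\BPS(\sv,\beta)=\sum_{j\mid(\sv,\beta)}\frac{\mu(j)}{j^2\,c(\sv/j)}\,N(\sv/j,\beta/j).
\]
Let $j$ be prime to $p$. Then $\sv/j$ has the same $m_i$ and $\varepsilon$ as $\sv$, and $c(\sv/j)$ has $p$-part $m_1m_2$. If $p$ divides $\sv$, then $p^2c(\sv/pj)=\varepsilon\,c(\sv/j)$. The terms indexed by $j$ and $pj$ therefore add up to
\[
\frac{\mu(j)}{j^2\,c(\sv/j)}\Big(N(\sv/j,\beta/j)-\varepsilon\,N(\sv/pj,\beta/pj)\Big),
\]
which is $p$-integral by \eqref{eq:main}.
\end{proof}

Theorem~\ref{thm:intro} follows from Theorem~\ref{thm:main}, Lemma~\ref{lem:good} and the next statement.

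\begin{cor}
If $(X,D)$ is an affine log Calabi--Yau surface pair with maximal boundary, then \eqref{eq:main} holds for every prime, and all $\BPS(\sv,\beta)$ are integers.
\end{cor}

\begin{proof}
By Remark~\ref{rmk:blowup} and \cite[Proposition 1.3]{GHK}, we may assume that $X$ is the blow-up of a smooth toric surface at smooth points of its boundary. These points are distinct, since $U$ contains no complete curve. Let $\xi_1,\dots,\xi_s$ be their coordinates in the one-dimensional torus orbits. By \cite{Goo}, there is an ample divisor $A=\sum a_jD_j$ with all $a_j>0$. Deforming the $\xi_i$ over a formal disc gives a good model with residue field $\CC$. So by Theorem~\ref{thm:spec} we may assume that the $\xi_i$ are algebraically independent over $\QQ$.

Given $p$, choose $R$ so that the reductions of the $\xi_i$ are algebraically independent over $\mathbb{F}_p$. The interior of the special fibre contains no complete curve. Indeed, its equation would be a Laurent polynomial whose edge polynomials have their roots among the $\xi_i$, and multiplying these roots around the Newton polygon would give a non-trivial relation $\prod\xi_i^{b_i}=\pm1$. By the Nakai criterion, $A$ is ample on the special fibre. Hence $\cU$ is affine, and $p$ is good by Lemma~\ref{lem:good}.
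\end{proof}

Put $\langle v_1,\dots,v_k\rangle(q)=\sum_\beta N(\sv,\beta)\,q^\beta$. If $U$ is affine log Calabi--Yau and contains a dense torus, and the intersections of boundary components are connected, this is the $\vartheta_0$-coefficient of the product $\vartheta_{v_1}\cdots\vartheta_{v_k}$ of theta functions in the mirror algebra \cite[Theorem 1.2]{KY}. See \cite{Joh} for the Gross--Siebert mirror.

\begin{cor}
Let $(X,D)$ be an affine log Calabi--Yau pair and let $p$ be a good prime. For all $r\geq1$,
\[
\langle p^rv_1,\dots,p^rv_k\rangle(q)\equiv\langle p^{r-1}v_1,\dots,p^{r-1}v_k\rangle(q^p)\pmod{p^{2r}}.
\]
\end{cor}

\begin{proof}
Apply \eqref{eq:main} to $p^r\sv$. If $\varepsilon=-1$, then $p^{2r}=4$, and \eqref{eq:main} applied to $\sv$ shows that the right-hand side is even. So the sign can be dropped.
\end{proof}

\begin{ex}
Let $X=\PP^1\times\PP^1$, with boundary the curves $y=x$ and $y=2x$, and $k=2$. In bidegree $(a,b)$ the maximal tangencies are $d_1=d_2=a+b$. Writing a map as $x=P_1/P_2$, $y=P_3/P_4$, the conditions \eqref{eq:Y} determine $P_1P_4$ and $P_2P_3$ up to a common scalar, so $N=\binom{a+b}{a}^2$. For $a=1$ this equals $d_1d_2$. The modulus in \eqref{eq:main} therefore cannot be increased in general.
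\end{ex}

Section~\ref{sec:tools} collects the tools we need. Theorems~\ref{thm:spec} and~\ref{thm:charp} are proved in Sections~\ref{sec:geom} and~\ref{sec:inf}.

\section{Methods}\label{sec:tools}

\subsection{The geometric side: cohomology of function fields}

Let $R$ and $\ell$ be as in Definition~\ref{def:good}, and trivialise all Tate twists. For an integral scheme $S$ of finite type over $R$, such as a variety over $\kk$, put
\[
\bH^i(S):=\varinjlim H^i(S',\QQ_\ell),
\]
where $S'$ runs over the dense open subsets of $S$. A rational function $u\neq0$ has a Kummer class $(u)\in\bH^1(S)$. On a $\kk$-variety, constants have class zero. We use the following standard facts.

\begin{enumerate}[(H1)]
\item The cohomology of an affine $\kk$-variety vanishes above its dimension.
\item Pull-back along a dominant map of $\kk$-varieties is injective on $\bH^i$. (Restrict to a multisection and take the trace.)
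\item By absolute purity \cite{Fuj}, a prime divisor $E$ on a normal $S$ has a residue map $\partial_E\colon\bH^i(S)\to\bH^{i-1}(E)$, with $\partial_E(u)=\ord_Eu$. If $\eta$ extends over the generic point of $E$, then $\partial_E\eta=0$ and $\partial_E(\xi\cup\eta)=\partial_E\xi\cup\eta|_E$. Let $E'$ be a regular divisor in a regular scheme $S'$, and let $f\colon S\to S'$ map $E$, but not $S$, into $E'$. Then
\[
\partial_Ef^*\eta=\ord_E(f^*E')\cdot(f|_E)^*\partial_{E'}\eta\qquad\text{for }\eta\in H^i(S'\setminus E',\QQ_\ell).
\]
\item Let $S$ be a smooth variety over $\kk$ or $K$, and let $C=\PP^1\setminus\{x_1,\dots,x_k\}$, with $k\geq1$ and the $x_i$ in the ground field. By the K\"unneth formula, every $\eta\in H^n(S\times C,\QQ_\ell)$ has the form
\[
\eta=\eta_0+\sum_{i=2}^k\Big(\frac{t-x_i}{t-x_1}\Big)\cup\eta_i,
\]
where the $\eta_i$ come from $S$ and $\eta_0=\eta|_{t=\infty}$.
\end{enumerate}

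The next lemma will replace generic smoothness.

\begin{lem}\label{lem:dep}
Let $g\colon S\dashrightarrow V$ and $q\colon S\dashrightarrow W$ be dominant maps of $\kk$-varieties, let $d=\dim V$, and let $0\neq\rho\in\bH^d(V)$. If $g^*\rho\in q^*\bH^d(W)$, then every element of $g^*\kk(V)$ is algebraic over $q^*\kk(W)$.
\end{lem}

\begin{proof}
After shrinking, the varieties are affine, the maps are regular, and $g^*\rho=q^*\gamma$ in $H^d(S,\QQ_\ell)$ for some $\gamma\in H^d(W,\QQ_\ell)$. If the conclusion fails, the image of $S$ in $W\times V$ has dimension greater than $\dim W$. Then $q(g^{-1}(y))$ has codimension $d'<d$ in $W$ for general $y\in V$. A general linear section $W'\subset W$ of dimension $d'$ meets these sets for general $y$. So some component $S'$ of $q^{-1}(W')$ dominates $V$. Now $g^*\rho|_{S'}\neq0$ by (H2), whereas $q^*\gamma|_{S'}=0$ by (H1).
\end{proof}

In particular, if $g\colon S\times\PP^1\dashrightarrow V$ is dominant and $g^*\rho$ comes from $S$, then $g$ factors through $S$.

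\subsection{The infinitesimal side: Frobenius kernels of the affine group}\label{sec:kernels}

Here and in Section~\ref{sec:inf}, $\kk$ is any algebraically closed field of characteristic $p$. We refer to \cite[Part I]{Jan} for group schemes and their representations. Fix powers $m_1\leq m_2$ of $p$. For $e\mid m_1$, consider the subgroup schemes
\[
H_e=\{a^e=1,\ b^e=0\}\ \subset\ G=\{a^{m_2}=1,\ b^{m_1}=0\}
\]
of the group of affine transformations $t\mapsto at+b$. They are infinitesimal, of orders $e^2$ and $m_1m_2$. The subgroup $H_e$ is the kernel of a power of Frobenius, so it is normal, and the quotient of $\PP^1$ by $H_e$ is $F_e\colon t\mapsto t^e$. The subgroup $\mu_e=\{b=0\}\subset H_e$ is linearly reductive.

Let $P_e$ be the $H_e$-module of polynomials of degree less than $e$. We call an $H_e$-module \emph{standard} if it is a finite direct sum of copies of $P_e$. Let $Q_e=\cO(G/\mu_e)$.

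\begin{lem}\label{lem:rep}
\begin{enumerate}[(a)]
\item A standard module is injective, and its dual is generated by $\mu_e$-invariant vectors.
\item For $e'\mid e$, a standard $H_e$-module is a standard $H_{e'}$-module.
\item The stabiliser in $H_e$ of a vector in a standard module is $H_{e'}$ for some $e'\mid e$.
\item $Q_e$ is an injective $G$-module and a standard $H_e$-module.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Restriction to the orbit of $t=0$ identifies $P_e$ with $\cO(H_e/\mu_e)$. This module is induced from a linearly reductive group, hence injective. Its dual is generated by evaluation at $0$.

(b) We have $P_e=\bigoplus_{0\leq i<e/e'}t^{ie'}P_{e'}$.

(c) Let $e'\mid e$ be maximal such that all components of the vector are polynomials in $t^{e'}$. Passing to $H_e/H_{e'}\cong H_{e/e'}$, we may assume that $e'=1<e$. Some component then has non-zero derivative, so it is not killed by any non-zero vector field. Thus the stabiliser has zero Lie algebra, and is trivial.

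(d) Injectivity follows as in (a). The functions $a^{ei}b^j$ with $0\leq ei<m_2$ and $0\leq j<m_1$ form a basis of $Q_e$. The group $H_e$ fixes $a^e$ and $b^e$, and acts on $b$ as it does on $t$.
\end{proof}

\section{The geometric side: proof of Theorem~\ref{thm:spec}}\label{sec:geom}

Fix a good model, and write $U=\cU_\kk$.

\subsection{Curves through the generic point}

\begin{lem}\label{lem:generic}
Let $S$ be a $\kk$-variety, let $C=\PP^1\setminus\{x_1,\dots,x_k\}$ with $k\geq1$ and $x_i\in\kk$, and let $f\colon S\times C\to U$ be a morphism. Write $\ev_c=f(\cdot,c)$, and suppose that $\ev_\infty$ is dominant.
\begin{enumerate}[(a)]
\item If $k=1$, then $f$ factors through $S$.
\item For each $c\in C(\kk)$, the map $\ev_c$ is dominant and $\ev_c^*\kk(U)$ is algebraic over $\ev_\infty^*\kk(U)$.
\item Let $y\colon S\dashrightarrow X'$ be the value of $f$ at $x_1$, in a simple normal crossings compactification $X'$ of $U$. If $y$ lands generically in $U$, then $y^*\omega\neq0$ in $\bH^n(S)$. If it lands generically in exactly one boundary component $D'$, and $\rho=\partial_{D'}\omega$, then $y^*\rho\neq0$ in $\bH^{n-1}(S)$. In particular $y$ dominates $U$, respectively $D'$.
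\end{enumerate}
\end{lem}

\begin{proof}
We may assume $S$ smooth. Decompose $\eta=f^*\omega$ as in (H4). Then $\eta_0=\ev_\infty^*\omega$ is non-zero in $\bH^n(S)$ by (H2). If $k=1$, then $\eta=\eta_0$, and (a) follows from Lemma~\ref{lem:dep}. Constants have zero Kummer class, so $\ev_c^*\omega=\eta_0$. Thus $\ev_c$ is dominant by (H1), and Lemma~\ref{lem:dep} gives (b).

For (c), let $\partial$ be the residue along $t=x_1$. As $(t-x_1)\cup(t-x_1)=0$, we have
\[
\partial\big((t-x_1)\cup\eta\big)=\eta_0\neq0 .
\]
In the first case the left-hand side is $y^*\omega$. In the second, let $\nu$ be a local equation of $D'$, and write $f^*\nu=u\cdot(t-x_1)^w$ with $w>0$ and $u$ a unit along $t=x_1$. The class $\partial_{D'}((\nu)\cup\omega)$ has degree $n>\dim D'$, so it vanishes locally. By (H3),
\[
0=\partial f^*\big((\nu)\cup\omega\big)=w\,\eta_0\pm w\,y^*\rho\cup(u|_{t=x_1}).
\]
Hence $y^*\rho\neq0$. Dominance follows from (H1).
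\end{proof}

Lift the given $x_i\in\kk$ to elements of $R$, still called $x_i$. Such lifts are Zariski dense in $\bA^k_K$, so we may take them general in the sense of Section~\ref{sec:log}. Let $O$ be the local ring of $\cU$ at the generic point of $U$. It is a discrete valuation ring with residue field $\kk(U)$. Let $z\in\cU(O)$ be the tautological point, and let $\cY=Y(\sv,\beta;\sx,z)$, a separated $O$-scheme of finite type. Its generic fibre has length $N(\sv,\beta)$, and its geometric special fibre is the scheme of Theorem~\ref{thm:spec}. We must show that $\cY$ is finite and flat over $O$.

A map of class $\beta$ is determined by its values at a bounded number of points. By Lemma~\ref{lem:generic}(b), every point of the special fibre therefore has residue field algebraic over $\kk(U)$. So $\cY$ is quasi-finite. By Section~\ref{sec:log}, it is formally cut out in a smooth $O$-scheme by as many equations as the relative dimension. Hence it is flat.

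\subsection{Absence of bubbles}

By Zariski's main theorem, finiteness of $\cY$ reduces to the following statement. Let $L$ be a finite extension of the fraction field of $O$, and let $O'\subset L$ be a discrete valuation ring dominating $O$.

\begin{prop}
Every $f\in\cY(L)$ extends to a point of $\cY(O')$.
\end{prop}

\begin{proof}
We may replace $L$ by finite extensions. The ring $O'$ is the local ring of a normal $R$-scheme $W$ of finite type along a prime divisor $S$ of its special fibre, and $\kk(S)$ is finite over $\kk(U)$. Let $\varpi$ be a uniformiser and $|\cdot|$ the absolute value. Choose generators $g_\alpha$ of the $R$-algebra $\cO(\cU)$. The rational functions $g_\alpha\circ f$ have poles only at the $x_i$.

\emph{Step 1: away from the contact points.} Expand $g_\alpha\circ f=\sum_{j\geq0}a_{\alpha j}t^{-j}$. The coefficients are bounded, since there are no poles in $|t|>1$. Also $|a_{\alpha0}|\leq1$, since $f(\infty)=z$. Suppose that some $|a_{\alpha j}|>1$. After extending $L$, there is an $r\in L$ with $|a_{\alpha j}r^j|\leq1$ for all $\alpha,j$, and with equality for some $\alpha$ and some $j\geq1$. Necessarily $|r|<1$. The series $\sum_j a_{\alpha j}r^j\tau^j$ then reduce to polynomials in $\tau$, not all constant. They define a non-constant map $\bA^1_{\kk(S)}\to U$ through the generic point of $U$, contradicting Lemma~\ref{lem:generic}(a).

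So the $g_\alpha\circ f$ are regular at the generic point of the special fibre of $\PP^1_{O'}$. By normality, $f$ extends to a morphism $\PP^1_{O'}\setminus\bigcup_i\{t=x_i\}\to\cU$. Lemma~\ref{lem:generic} applies to its reduction $\bar f$.

\emph{Step 2: at the contact points.} By symmetry it is enough to extend $f$ over the closed point $\bar x_1$ of the section $t=x_1$. Put $y=\bar f(\bar x_1)$. If $y$ lies on two boundary components, blowing up their intersection in $\cX$ lowers the total contact order of $\bar f$ at $\bar x_1$. It suffices to extend $f$ as a map to such a blow-up. We may therefore assume that either $y\in U$, or $y$ lies on a single boundary component $D'$ of the special fibre. In the latter case put $\rho=\partial_{D'}\omega$.

After extending $L$, the map $f$ extends to a nodal model of $\PP^1_L$ which dominates $\PP^1_{O'}$. It is enough to show that the tree of components over $\bar x_1$ is contracted by $f$. Suppose not, and let $E$ be a non-contracted component of this tree at minimal distance from the main component. After a further extension, $E$ corresponds to a disc $\{|t-c|\leq|r|\}$ with $c,r\in O'$, $|c-x_1|<1$ and $|r|<1$. It has coordinate $\tau=(t-c)/r$, and $\tau=\infty$ is its node on the side of the main component. By minimality, the restriction $f_E\colon\PP^1_{\kk(S)}\to\cX_\kk$ satisfies $f_E(\infty)=y$.

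For $i\neq1$, the function $t-x_i$ is a unit along $E$ with constant reduction. After division by an element of $L^\times$, the function $t-x_1$ is also a unit along $E$. Its reduction has the form $\tau-\tau_1$ if $x_1$ lies in the disc, and is constant otherwise. We apply (H4) to $f^*\omega$ over a dense open subset of $W_K$, and then (H3). This shows that each of the classes $\partial_Ef^*\omega$ and $\partial_E((\varpi)\cup f^*\omega)$ has the form
\begin{equation}\label{eq:form}
\gamma+(\tau-\tau_1)\cup\gamma',\qquad\gamma,\gamma'\in\bH^\bullet(S),
\end{equation}
where the second term is absent if $x_1$ is not in the disc. Note that $\gamma'=0$ whenever the class has no residue at $\tau=\infty$. There are three cases.

\begin{enumerate}[(1)]
\item \emph{$y\in U$.} Then $\partial_E((\varpi)\cup f^*\omega)=f_E^*\omega$, which has no residue at $\tau=\infty$. So $f_E^*\omega$ comes from $S$. The map $f_E$ dominates $U$ by Lemma~\ref{lem:generic}(c). By Lemma~\ref{lem:dep} it is constant in $\tau$, a contradiction.

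\item \emph{$y\in D'$ and $f(E)\subset D'$.} Then $\partial_Ef^*\omega$ is a positive multiple of $f_E^*\rho$. This class has no residue at $\tau=\infty$, because $y$ lies on no other boundary component. So $f_E^*\rho$ comes from $S$. By Lemma~\ref{lem:generic}(c), $f_E$ dominates $D'$ and $\rho\neq0$ in $\bH^{n-1}(D')$. Lemma~\ref{lem:dep} gives the same contradiction.

\item \emph{$y\in D'$ and $f(E)\not\subset D'$.} The generic point of $E$ maps to $U$, so $f_E^*\omega$ has the form \eqref{eq:form}. Its residue at $\tau=\infty$ is a positive multiple of $y^*\rho\neq0$. Hence $x_1$ lies in the disc, and the $g_\alpha\circ f$ have no poles on the annulus $|r|<|t-c|<1$. Their Gauss norms at both ends are at most $1$, so they are bounded by $1$ on the annulus. Thus the images of all points of the annulus reduce into $U$. But some of these points specialise to the node $\tau=\infty$, which maps to $y\notin U$.
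\end{enumerate}

So $f$ extends to $\PP^1_{O'}$. By Step 1 the divisors $f^*\cD_j$ have no vertical component, and so \eqref{eq:Y} holds over $O'$.
\end{proof}

This completes the proof of Theorem~\ref{thm:spec}.

\section{The infinitesimal side: proof of Theorem~\ref{thm:charp}}\label{sec:inf}

We keep the notation of Section~\ref{sec:kernels}, and define $\varepsilon$ by \eqref{eq:eps}. Being infinitesimal, $G$ preserves every open subset of a $G$-scheme.

\subsection{Admissible schemes}

\begin{defn}
Let $Y$ be a finite $G$-scheme with a single point $y$, and let $e\mid m_1$. We call $Y$ \emph{admissible of level $e$} if the stabiliser of $y$ is $H_e$ and there is an equivariant closed immersion of $Y$ into a smooth $G$-scheme $V$, with ideal $I\subset\cO_{V,y}$, such that:
\begin{enumerate}[(i)]
\item the $H_e$-module $T_yV$ is standard;
\item the $H_e$-module $(I/\fm_yI)^\vee$ is isomorphic to a submodule of $T_yV$.
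\end{enumerate}
\end{defn}

\begin{ex}\label{ex:fibre}
Let $\sigma\colon V\to V'$ be an equivariant map of smooth $G$-schemes of equal dimension, and let $y'\in V'$ be fixed by $G$. Let $y$ be an isolated point of $\sigma^{-1}(y')$ with stabiliser $H_e$. If $T_yV$ and $T_{y'}V'$ are standard $H_e$-modules, then the component of $\sigma^{-1}(y')$ at $y$ is admissible, because $T^\vee_{y'}V'$ surjects onto $I/\fm_yI$.
\end{ex}

For admissible $Y$, put
\[
\delta(Y):=\len Y-\varepsilon\,\len Y^{H_p}\ \in\ \ZZ/m_1m_2\ZZ ,
\]
where $Y^{H_p}$ is the fixed subscheme, understood to be empty if $m_1=1$. The heart of the proof is the following fixed point congruence.

\begin{prop}\label{prop:key}
If $Y$ is admissible, then $\delta(Y)=0$.
\end{prop}

We first put all admissible schemes of a given level into a common linear family.

\begin{lem}\label{lem:normal}
Let $Y$ be admissible of level $e$, and let $A=Q_e^{\oplus h}$ with $h$ sufficiently large. Then $Y$ is equivariantly isomorphic to a connected component of $\sigma^{-1}(0)$, for some equivariant polynomial map $\sigma\colon A\to A$.
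\end{lem}

\begin{proof}
By Lemma~\ref{lem:rep}(a) and linear reductivity, there are $\mu_e$-invariant functions $\varphi_1,\dots,\varphi_h\in\fm_y$ whose differentials generate $T_y^\vee V$ as an $H_e$-module. We can increase $h$ by adding zeros. After shrinking $V$, the formula
\[
\iota(x)=\big(g\mapsto\varphi_i(g^{-1}x)\big)_{i=1}^h
\]
defines an equivariant map $\iota\colon V\to A$. The cotangent map $A^\vee\to T_y^\vee V$ is $H_e$-linear and its image contains the $d\varphi_i$, so it is onto. Hence $\iota$ embeds $Y$ in $A$, and we identify $y$ with $\iota(y)$.

Let $J\subset\cO(A)$ be the ideal of $Y$. There is an exact sequence of $H_e$-modules
\[
(A/T_yV)^\vee\longrightarrow J/\fm_yJ\longrightarrow I/\fm_yI\longrightarrow0 .
\]
The last term is a quotient of the projective module $T_y^\vee V$. Therefore $J/\fm_yJ$ is a quotient of $(A/T_yV)^\vee\oplus T_y^\vee V\cong A^\vee$.

Let $\mathfrak o\subset\cO(A)$ be the ideal of the orbit $Gy\cong G/H_e$. Equivariant coherent sheaves on this orbit are equivalent to $H_e$-modules, by taking the fibre at $y$. So the $H_e$-linear surjection $A^\vee\to J/\fm_yJ$ comes from a $G$-linear map $A^\vee\to J/\mathfrak oJ$. This lifts to a $G$-linear map $A^\vee\to J$, since $A^\vee$ is projective by Lemma~\ref{lem:rep}(d). The lift defines $\sigma$. By Nakayama's lemma, the components of $\sigma$ generate $J$ near $y$.
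\end{proof}

\subsection{The binomial model}

\begin{lem}\label{lem:model}
For each $e\mid m_1$ with $e>1$, there is an admissible scheme $M_e$ of level $e$ with
\[
\len M_e^{H_e}=m_1m_2/e^2\qquad\text{and}\qquad\delta(M_e)=0 .
\]
\end{lem}

\begin{proof}
Let $\Div^r$ be the affine space of monic polynomials of degree $r$, that is, of effective divisors of degree $r$ on $\bA^1$. The sum map
\[
\Div^e\times\Div^{m_1-e}\times\Div^e\times\Div^{m_2-e}\longrightarrow\Div^{m_1}\times\Div^{m_2}
\]
is equivariant, finite and flat of degree $\binom{m_1}{e}\binom{m_2}{e}$. Let $M_e$ be its fibre over the $G$-fixed point $(m_1[0],m_2[1])$. It has a single point. Its stabiliser is that of the pair $(e[0],e[1])$, which is $H_e$. If $e\mid r$, the tangent space to $\Div^r$ at a polynomial in $t^e$ is the space of polynomials of degree less than $r$, a standard module. So $M_e$ is admissible by Example~\ref{ex:fibre}.

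For $e'\mid e$ and $e'\mid r$, the $H_{e'}$-fixed scheme in $\Div^r$ consists of the polynomials in $t^{e'}$. Hence
\[
\len M_e^{H_{e'}}=\binom{m_1/e'}{e/e'}\binom{m_2/e'}{e/e'} .
\]
Taking $e'=e$ gives the first formula. The second is a case of the Jacobsthal--Kazandzidis congruence (see \cite{Mes}), and we recall the argument. For a power $m\geq e$ of $p$, we have $\binom me=\frac me\prod_{0<i<e}\frac{m-i}{i}$, and each factor of the product is a $p$-adic unit. So $\len M_e^{H_p}$ is divisible by $m_1m_2/e^2$, and
\[
\len M_e=\Pi(m_1)\,\Pi(m_2)\,\len M_e^{H_p},\qquad \Pi(m):=\prod_{0<i<e,\ p\nmid i}\frac{m-i}{i}.
\]
It remains to check that $\Pi(m_1)\Pi(m_2)\equiv\varepsilon$ modulo $e^2$. If $e>2$, then $\varepsilon=1$. The factors indexed by $i$ and $e-i$ pair off, with product $1+\frac{m(m-e)}{i(e-i)}\equiv1$. If $e=2$, then $\Pi(m)=m-1$ is congruent modulo $4$ to $1$ for $m=2$ and to $-1$ for $m>2$. This matches \eqref{eq:eps}.
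\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

We use induction on the level $e$ and, for fixed level, on the length. If $e=1$, then $G$ acts freely. So $Y^{H_p}$ is empty, and $Y\to Y/G$ is locally free of rank $m_1m_2$ \cite[\S12]{Mum}. Thus $\delta(Y)=0$.

Let $e>1$. Use Lemma~\ref{lem:normal} to realise both $Y$ and $M_e$ in the same $A$, as the components at $y_0$ and $y_1$ of the zero schemes of $\sigma_0$ and $\sigma_1$.

\emph{Step 1: an irreducible family.} Let $A_e\subset A^{H_e}$ be the set of points with stabiliser exactly $H_e$. It is open in the vector space $A^{H_e}$, since it is the locus where $\mathrm{Lie}(G/H_e)\to A^{H_e}$, $\xi\mapsto\xi y$, is injective. For $y\in A_e$ and $w\in A^{H_e}$, the map $gy\mapsto gw$ on the orbit of $y$ extends to an equivariant polynomial map $A\to A$, because $A^\vee$ is projective. By quasi-compactness of $A_e$, there is then a finite-dimensional space $\Sigma$ of equivariant polynomial maps, containing $\sigma_0$ and $\sigma_1$, such that evaluation $\Sigma\to A^{H_e}$ is onto at every $y\in A_e$. Thus
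\[
\{(\sigma,y)\in\Sigma\times A_e\ :\ \sigma(y)=0\}
\]
is a vector bundle over $A_e$. Let $Z$ be the open subset on which $y$ is isolated in $\sigma^{-1}(0)$. It is smooth and irreducible, and contains $(\sigma_0,y_0)$ and $(\sigma_1,y_1)$. By Example~\ref{ex:fibre}, each point of $Z$ defines an admissible scheme $Y_{\sigma,y}$ of level $e$. Local multiplicities are constructible, so $\delta(Y_{\sigma,y})$ takes a constant value $\delta_{\rm gen}$ on a dense open subset $Z'\subset Z$.

\emph{Step 2: conservation of number.} Given $(\sigma,y)\in Z$, choose a smooth pointed curve $(B,0)$ and a map $s\mapsto(\sigma^s,y^s)$ from $B$ to $Z$ which sends $0$ to $(\sigma,y)$ and all other points into $Z'$. Replace $B$ by an \'etale neighbourhood of $0$. The zero scheme of $(\sigma^s)_s$ in $A\times B$ then has an open subscheme $\cY$ which is finite over $B$, has special fibre $Y_{\sigma,y}$, and contains the section $y^s$.

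For $e'\mid e$, the fixed scheme $\cY^{H_{e'}}$ is locally cut out in $A^{H_{e'}}\times B$ by $\dim A^{H_{e'}}$ equations, since $\sigma^s$ preserves $A^{H_{e'}}$. So it is flat over $B$, and the lengths of its fibres are constant.

After shrinking $B$, we may assume that $\cY^{H_e}\subset A_e\times B$. We claim that every closed point of $\cY$ then has stabiliser $H_{e'}$ for some $e'\mid e$. By Lemma~\ref{lem:rep}(c), its stabiliser $G'$ satisfies $G'\cap H_e=H_{e'}$ for some $e'\mid e$. If $e'=e$, the point lies in $A_e$. If $e'<e$, then $G'/H_{e'}$ meets the first Frobenius kernel $H_{pe'}/H_{e'}$ of $G/H_{e'}$ trivially, so it is trivial. This proves the claim.

By Lemma~\ref{lem:rep}(b) and Example~\ref{ex:fibre}, a fibre of $\cY$ over $s\neq0$ is the disjoint union of $Y_{\sigma^s,y^s}$ and of further admissible schemes $Y_1,\dots,Y_r$. These have level at most $e$ and length less than $\len Y_{\sigma,y}$. Constancy of lengths for $e'=1$ and $e'=p$ gives
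\begin{equation}\label{eq:cons}
\delta(Y_{\sigma,y})=\delta_{\rm gen}+\sum_{i=1}^r\delta(Y_i).
\end{equation}

\emph{Step 3: conclusion.} Apply Step 2 to $(\sigma_1,y_1)$. The $H_e$-fixed scheme of each fibre of $\cY$ has length $m_1m_2/e^2$, by Lemma~\ref{lem:model}. Every component of level $e$ contributes at least this much, because its fixed scheme contains an orbit $G/H_e$. So all the $Y_i$ have level less than $e$, and $\delta(Y_i)=0$ by induction. Now \eqref{eq:cons} gives $\delta_{\rm gen}=\delta(M_e)=0$.

Finally apply Step 2 to $(\sigma_0,y_0)$. Each $Y_i$ has smaller level than $Y$, or the same level and smaller length. By induction and \eqref{eq:cons}, $\delta(Y)=0$. \qed

\subsection{Spaces of maps}

Let $Y=Y(\sv,\beta;\sx,z)$ be as in Theorem~\ref{thm:charp}. The group $G$ fixes $\infty$. It preserves the divisor $m_1[0]$, and the divisor $m_2[x]$ for every $x\in\bA^1$. It therefore preserves the conditions \eqref{eq:Y}, and acts on $Y$ by reparametrisation.

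Suppose that $p\mid m_1$. A family of maps is $H_p$-invariant if and only if it factors through $F_p$. Since $F_p$ is faithfully flat and $F_p^*[x_i^p]=p[x_i]$, we obtain
\[
Y^{H_p}\cong Y(\sv/p,\beta/p;\sx^p,z).
\]
If $m_1=1$, both sides are empty by convention. Theorem~\ref{thm:charp} now follows by applying Proposition~\ref{prop:key} to each component of $Y$, thanks to the following lemma.

\begin{lem}
Every connected component $Y_f$ of $Y$ is admissible.
\end{lem}

\begin{proof}
Let $f$ be its point, and write $f=g\circ F_e$ with $e$ a maximal power of $p$. Then $e$ divides all contact orders, so $e\mid m_1$. Since $dg\neq0$, no non-zero vector field on $\PP^1$ kills $g$. So the stabiliser of $g$ in $G/H_e$ is trivial, and the stabiliser of $f$ in $G$ is $H_e$.

Choose distinct points $c_1,\dots,c_s\in\bA^1\setminus\{x_1,\dots,x_k\}$, and put $\Gamma=m_2\sum_i[c_i]$. Take $s$ so large that
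\[
H^0\big(f^*T(-\infty-\Gamma)\big)=0 .
\]
The scheme $V=\Hom(\Gamma,U)$ is smooth and carries an action of $G$. Restriction $Y_f\to V$ is equivariant and injective on tangent spaces, so it is a closed immersion. Let $I\subset\fm\subset\cO_{V,f|_\Gamma}$ be its ideal and the maximal ideal.

Consider the $H_e$-stable thickening $\widetilde Y=\Spec(\cO_{V,f|_\Gamma}/\fm I)$ of $Y_f$. We try to extend the universal map over $\widetilde Y$, subject to \eqref{eq:Y} and with restriction to $\Gamma$ prescribed by $\widetilde Y\to V$. The obstruction is a linear map
\[
\mathrm{ob}\colon(I/\fm I)^\vee\longrightarrow H^1\big(f^*T(-\infty-\Gamma)\big).
\]
It is $H_e$-linear, because it is functorial in the lifting problem and commutes with the flat base change $\kk\to\cO(H_e)$. It is also injective. Indeed, a non-zero element of the kernel would define a subscheme of $\widetilde Y$, strictly larger than $Y_f$, over which the universal map extends. Its inclusion into $V$ would then factor through $Y_f$.

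It remains to show that $H^1(f^*T(-\infty-\Gamma))$ and $T_{f|_\Gamma}V=H^0(f^*T|_\Gamma)$ are standard of the same dimension. Both have dimension $n\deg\Gamma$, since $\deg f^*T=0$. Multiplication of functions gives an $H_e$-equivariant isomorphism $P_e\otimes\cO(-\infty)\cong F_{e*}\cO(-\infty)$. By the projection formula,
\[
H^i\big((F_e^*\mathcal{E})(-\infty)\big)\cong P_e\otimes H^i\big(\mathcal{E}(-\infty)\big)
\]
is standard for every coherent sheaf $\mathcal E$ on $\PP^1$. Writing $\Gamma=F_e^*\Gamma'$, we conclude by taking $\mathcal E=g^*T(-\Gamma')$ and $\mathcal E=g^*T|_{\Gamma'}$.
\end{proof}

\end{document}
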